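# Absence of exponentially localized integrals of motion for disordered interacting bosons in one dimension

Claude

*Autonomous unpublished manuscript*

**A one-dimensional (1D) gas of short-range interacting bosons in a random potential has been predicted to become a many-body localized insulator below a finite critical temperature. Such a phase is now identified by conserved quantities that are exponentially localized in space. Here we prove that the gas has no such quantity. For any smooth short-range repulsion, any strength of smooth Gaussian disorder, any chemical potential and any temperature $T>0$, every bounded integral of motion with tails $\exp(-r^a)$, $a>4/5$, reduces to a constant in the thermodynamic limit. The tails are measured in the thermal state, so the theorem also covers localization restricted to states below a many-body mobility edge. The proof is non-perturbative in both interaction and disorder. It shows that the predicted transition line cannot bound a localized phase in this standard sense.**

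Disorder localizes a single particle in 1D, and the occupation numbers of the localized states are conserved. Whether this structure survives interactions at finite temperature is the problem of many-body localization [2]. For continuum bosons, Aleiner, Altshuler and Shlyapnikov [1] addressed it by counting two-body resonances. They obtained a line in the temperature-disorder plane that separates a fluid from a perfect insulator, and the estimate was later extended to strong coupling [3]. The insulator has since received a precise meaning: the occupation numbers, dressed by the interaction, remain conserved and acquire only exponentially small tails [4,5]. Such local integrals of motion have been constructed for spin chains, under a hypothesis on level statistics [6,7] or for singular bond disorder [7].

In the continuum the question is disputed. Hot regions [8] and hot particles [9] have been argued to destroy the insulator, the latter in lowest order in the interaction. Other estimates find it stable against hot particles [10,11], and a recent renormalization group study gives either answer, depending on the truncation [12]. These arguments are all heuristic. In this paper we take the idea of a hot particle from Ref. [9], which is the closest earlier work, and prove a theorem valid at every coupling. It excludes not only a complete set of exponentially localized integrals of motion but even a single one. We do not prove that the dc conductivity is non-zero.

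## I. Local integrals of motion in a continuum

We set $\hbar=2m=k_B=1$ and $\beta=1/T$. On the ring $|x|\le L/2$ the Hamiltonian is

$$H=\sum_i\big[p_i^2+U(x_i)\big]+\sum_{i<j}w(x_i-x_j).\tag{1}$$

It acts in the bosonic Fock space, with the chemical potential included in $U$. The thermal state is $\rho=e^{-\beta H}/Z$. The interaction is smooth, even and non-negative, with $w(0)>0$. We choose the unit of length so that $w$ vanishes outside $[-1,1]$, and write $g=\int w$.

The potential is a fixed smooth function on the line with two properties:

$$|U^{(j)}(x)|\le C_j\,\ell(x)\quad\text{for all }j,\qquad \ell(x)=\ln(e+|x|);\tag{2}$$

$$(U'')^2+(U''')^2>0,\qquad x\mapsto(U''',U^{(4)},U^{(5)})\ \text{is one-to-one}.\tag{3}$$

Within unit distance of $\pm L/2$ it is modified to make it periodic, in any way that preserves (2).

A stationary Gaussian potential with a smooth covariance and a non-zero spectral density has both properties almost surely, whatever its amplitude and correlation length. Equation (2) follows from the Borel-Cantelli lemma. For Eq. (3), the vector $(U'',U''')$ at one point is a non-degenerate Gaussian vector, and so is the difference of the triples at two distinct points. A smooth random map $\mathbb R^d\to\mathbb R^{d+1}$ with locally bounded density almost surely avoids zero [13].

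Let $\tau=\tau_L$ be self-adjoint, with $\|\tau\|\le1$, and let it commute with $H$ and the particle number $N$. We define its tail by

$$\epsilon_L(r)=\min_{\tau_r}\ \rho\big((\tau-\tau_r)^2\big)^{1/2},\tag{4}$$

where $\tau_r$ is self-adjoint, supported in $[-r,r]$, and of norm at most one. Averaging over the global phase, we may take $\tau_r$ to commute with $N$. The tail (4) never exceeds the operator-norm tail, and atypical states enter it only with their thermal weight.

**Theorem.** *Suppose that for some $b>0$, $a>4/5$ and $C$ independent of $L$,*

$$\epsilon_L(r)\le Ce^{-r^b}\quad(r<L/2),\qquad \epsilon_L(L/5)\le e^{-L^a}.\tag{5}$$

*Then $\rho(\tau^2)-\rho(\tau)^2\to0$ as $L\to\infty$, along any sequence of lengths on which (5) holds.*

Exponential tails satisfy (5) for any localization length. We may assume $a<1$.

The mechanism is as follows. A particle of large velocity $v$ displaces each boson it passes by about $2g/v^2$, so it acts on the gas as a rigid translation. Its thermal weight is $e^{-\beta v^2/4}$, but we show that it travels a distance of almost $v^{5/2}$. It can therefore arrive from beyond the tails of $\tau$, cross the origin and leave again. This forces $\tau$ to commute with translations, and in a random potential translations and $H$ together generate all local observables.

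We regard Hilbert-Schmidt operators $\Psi$ as vectors, on which observables act from the left. The thermal vector is $\Omega=\rho^{1/2}$, so that $\tau\Omega=\Omega\tau$. The spectral values of $\mathcal L\Psi=[H,\Psi]$ are called frequencies. We write $\hat n[f]=\sum_if(x_i)$, $J[h]=\sum_i\{h(x_i),p_i\}$ and $P=\sum_ip_i$. Constants $C$ do not depend on $L$ or on position.

Two standard facts will be used. If a bounded operator $B$ has frequencies only in $[-s,s]$, the Phragmén-Lindelöf principle applied to $e^{itH}Be^{-itH}$ gives

$$B\Omega=\Omega B',\qquad\|B'\|\le e^{\beta s/2}\|B\|.\tag{6}$$

For a state $\sigma$ and $0\le X\le1$, monotonicity of the relative entropy gives

$$\sigma(X)\le\frac{S(\sigma|\rho)+\ln2}{\ln[1/\rho(X)]}.\tag{7}$$

If $\sigma=W\rho W^\dagger$ with $W$ unitary, then $S(\sigma|\rho)$ is $\beta$ times the work $\rho(W^\dagger HW-H)$.

## II. Local fluctuations near thermal equilibrium

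Neither the density nor the momenta of the bosons are bounded, so we first control their fluctuations. A *local polynomial* is a finite sum of operators

$$A=\sum_{i_1,\dots,i_n\ \rm distinct}c(x_{i_1},\dots,x_{i_n})\,\partial_{i_1}^{m_1}\cdots\partial_{i_n}^{m_n}\tag{8}$$

with $c$ smooth and compactly supported. Local polynomials form an algebra closed under adjoints and under commutation with $H$.

**Lemma 1.** *Let $\|\Psi\|\le1$ and $\Psi\Psi^\dagger\le e^s\rho$, $s\ge0$. If the operator (8) has $|c|\le1$ and is supported within a distance $R$ of $x$, then*

$$\|A\Psi\|\le C[s+\ell(x)]^C,\tag{9}$$

*where $C$ depends on $R$, $n$ and the $m_j$. The same holds for any power of the number of particles in this interval.*

*Mean square density.* Let $N_x$ count the particles in $[x-1,x+1]$. We claim that every state $\sigma$ of finite energy obeys

$$\sigma(N_x^2)\le C[S(\sigma|\rho)+\ell(x)^2].\tag{10}$$

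Take smooth functions with $\chi^2+\bar\chi^2=1$, where $\chi=1$ on $[x-1,x+1]$ and $\chi=0$ outside $[x-2,x+2]$. The second quantization of the isometry $f\mapsto\chi f\oplus\bar\chi f$ maps $\sigma$ to a state of two gases, with marginals $\sigma_\chi$ and $\sigma_{\bar\chi}$ [14]. Let $\mathrm F=\langle H\rangle-TS$ be the free energy. Subadditivity of the entropy, $w\ge0$, and the identity $\chi p^2\chi+\bar\chi p^2\bar\chi=p^2+\chi'^2+\bar\chi'^2$ give

$$\mathrm F(\sigma_\chi)+\mathrm F(\sigma_{\bar\chi})\le\mathrm F(\sigma)+C\sigma(N_{x-1}+N_{x+1}).$$

Here $\mathrm F(\sigma_{\bar\chi})\ge\mathrm F(\rho)=\mathrm F(\sigma)-TS(\sigma|\rho)$. The state $\sigma_\chi$ lives in a Dirichlet box of length 4, where the free energy of the ideal gas is bounded below and the interaction is at least $N^2/C-CN$. Hence $\mathrm F(\sigma_\chi)\ge\sigma(N_x^2)/C-C\ell^2$. The supremum $y$ over $x$ of $\sigma(N_x^2)/[S(\sigma|\rho)+\ell^2]$ therefore obeys $y\le C+C\sqrt y$. This proves (10).

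*Large densities.* Put $\tilde N=\hat n[\chi^2]$, and let $\pi_j$ be the thermal probability that $\tilde N>j$. Define $B=\min\{1,(\tilde N-j)_+\}$, $z=\rho(B^2)$ and $\sigma=B\rho B/z$. Jensen's trace inequality [15] states that $\mathrm{Tr}\,B\rho B\ln(B\rho B)\le\mathrm{Tr}\,B^2\rho\ln\rho$. Together with $BHB-\frac12\{B^2,H\}=\sum_i|\partial_iB|^2$ it gives, for $j\ge1$,

$$S(\sigma|\rho)\le\ln(1/z)+Cj\pi_j/z .$$

Since $\sigma(\tilde N^2)\ge j^2$, Eq. (10) shows that for $j\ge C\ell$ either $z\le e^{-j^2/C}$ or $z\le C\pi_j/j$. As $\pi_{j+1}\le z$, induction yields $\pi_j\le e^{C\ell-j}$. In the state $\Psi$ the probability is at most $\min(1,e^s\pi_j)$. This proves the statement about particle numbers.

*Large momenta.* Let $\psi(y)$ be the field operator, and let $V(y)=U(y)+\sum_iw(y-x_i)$ be the potential felt by an added particle. For any smooth cutoff $\chi$ near $x$ put $\psi_q[\chi]=\int e^{-iqy}\chi\psi\,dy$. Denote by $\mathsf p$ any quantity $C(s+\ell)^C$. We show by induction on the integer $\nu$ that

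$$\|\psi_q[\chi]\Psi\|\le\mathsf p\,(1+|q|)^{-\nu}$$

for all $\chi$ and all $\Psi$ in the lemma. The bound on particle numbers covers $\nu=0$, and also $q^2\le1+4Ts$. For larger $q$ we use the equation of motion

$$(\mathrm{ad}_H+q^2)\psi_q[\chi]=c_q\equiv-2iq\,\psi_q[\chi']+\psi_q[\chi'']-\int e^{-iqy}\chi V\psi\,dy .$$

Let $0\le\theta\le1$ be smooth, equal to one near $-1$ and supported in $[-\frac32,-\frac12]$. With $\tilde\theta(\omega)=[1-\theta(\omega)]/(1+\omega)$,

$$\psi_q=\theta(\mathrm{ad}_H/q^2)\psi_q+q^{-2}\tilde\theta(\mathrm{ad}_H/q^2)c_q .$$

The first term lowers the energy by at least $q^2/2$. By detailed balance its norm on $\Psi$ is at most $e^{s/2-\beta q^2/4}\rho(\psi_q\psi_q^\dagger)^{1/2}\le\mathsf p\,e^{-\beta q^2/8}$. The function $\tilde\theta$ has an integrable Fourier transform, and the class of vectors in the lemma is invariant under $e^{itH}$. The second term is thus at most $Cq^{-2}\sup_\Psi\|c_q\Psi\|$.

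It remains to show that $\|c_q\Psi\|\le\mathsf p(1+|q|)^{1-\nu}$. Only the term with $V$ needs attention, and only for $\nu\ge2$. Each derivative of $V(y)$ is bounded by $C\mathsf N$, where $\mathsf N$ is $\ell$ plus the local particle number. Regard $\chi\psi\Psi$ as a vector-valued function of $y$. Since $\mathsf N$ commutes with $\partial_y$, Hölder's inequality for Sobolev norms gives, for $\nu_1<\nu_2$,

$$\|\mathsf N^j\chi\psi\Psi\|_{H^{\nu_1}}\le\|\chi\psi\Psi\|_{H^{\nu_2}}^{\nu_1/\nu_2}\,\|\mathsf N^{j\nu_2/(\nu_2-\nu_1)}\chi\psi\Psi\|_{L^2}^{1-\nu_1/\nu_2}.\tag{11}$$

The induction hypothesis allows $\nu_2=\nu-3/4$. Taking $\nu_1=\nu-1$ gives $\|\chi V\psi\Psi\|_{H^{\nu-1}}\le\mathsf p$, which closes the induction. In particular, the left side of (11) is at most $\mathsf p$ for all $j$ and $\nu_1$.

*General polynomials.* If $A$ is supported in an interval $I$, at most $N_I^n$ terms of (8) are non-zero in any configuration. The Cauchy-Schwarz inequality gives

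$$\|A\Psi\|^2\le\int_{I^n}\big\|(N_I+n)^{n/2}\,\partial^{m_1}\psi(y_1)\cdots\partial^{m_n}\psi(y_n)\Psi\big\|^2d^ny .$$

Insert cutoffs equal to one on $I$ and use $\prod_j|q_j|^{2m_j}\le\sum_j|q_j|^{2m}$, where $m=\sum m_j$. This moves all derivatives to one variable. Integration over the others gives powers of $\mathsf N$, and (11) completes the proof. ∎

## III. Cold states

We now isolate the states that differ from equilibrium by a small transfer of energy. A quantity is *negligible* if it is $O(L^{-M})$ for every $M$. A vector $B\Omega$ is *moderate* if $B=B\,1(H\le L^2)$ and $\|(H+L^2)^mB\|\le L^{C_m}$ for every $m$. It is *cold* if, in addition, its component with $|\mathcal L|>L^\delta$ is negligible for every $\delta>0$.

For numbers, $y\prec\lambda$ means $|y|\le L^\delta\lambda$ for every $\delta>0$ and large $L$. For operators, $A\prec\lambda$ means that $A$ preserves cold vectors and $\|A\Psi\|\prec\lambda\|\Psi\|$ on them, up to a negligible error. All bounds below are uniform in the positions involved.

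At fixed $N$, the Hamiltonian is a Laplacian plus a smooth potential whose derivatives are polynomially bounded in $N$ and $L$. Also $N^2\le CL(H+L^2)$. By elliptic regularity, differential and multiplication operators with polynomially bounded smooth coefficients preserve moderate vectors, as does $\tau$. They keep negligible moderate vectors negligible, because $\|A\Psi\|^2\le\|\Psi\|\,\|A^\dagger A\Psi\|$.

Since $Z\ge1$ and $\ln\mathrm{Tr}\,e^{-\beta H/2}\le CL\ln^2L$, the difference between $\Omega$ and the cold vector $1(H\le L^2)\Omega$ is negligible, even after multiplication by powers of $H$. We may thus treat $\Omega$ as cold.

A smooth frequency cutoff and Eq. (6) show that, for every $\delta>0$, a cold vector has the form

$$\Psi=\Omega B'+\text{(negligible moderate vector)},\qquad\|B'\|\le e^{L^\delta}.\tag{12}$$

Combining this with the first bound in (5), we find that

$$(\tau-\tau_r)\Psi\ \text{is negligible for cold }\Psi\text{ and }r\ge L^\delta,\ \text{for any }\delta>0.\tag{13}$$

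Clearly $\mathcal L$, $e^{it\mathcal L}$ and $\tau$ are all $\prec1$.

**Lemma 2.** *(i) A local polynomial of fixed order and support size, whose coefficients and their derivatives are $\prec1$, is $\prec1$.*

*(ii) Let $A$ be a sum of $O(L)$ such polynomials, all supported in $|x|>L^\delta$. Then $[A,\tau]$ is negligible on cold vectors.*

*(iii) Let $h$ be real and smooth, with bounded derivatives and $\int h=0$. Then $J[h]\prec\big(\sum_j\sup_{[j,j+1]}h^2\big)^{1/2}$.*

For (i), normalize $\Psi$, unless its norm is below $L^{-M}$, and apply (12) and Lemma 1. This bounds $A$ and every $\mathrm{ad}_H^jA$. Leibniz's rule then gives $\|\mathcal L^mA\Psi\|\prec\|\Psi\|+1$ for all $m$, so $A\Psi$ is cold.

For (ii), $A$ commutes with $\tau_r$ at $r=L^\delta$. By (13), $\langle\Psi_1,[A,\tau]\Psi_2\rangle$ is negligible for cold $\Psi_1,\Psi_2$. Now take $\Psi_1=[A,\tau]\Psi_2$, which is cold.

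For (iii), let $\sigma\le e^s\rho$ be a state, so that $S(\sigma|\rho)\le s$. Conjugation by $e^{i\lambda\hat n[f]}$ with $f'=h$ preserves the entropy and adds $\lambda\sigma(J[h])+\lambda^2\sigma(\hat n[h^2])$ to the energy. The relative entropy stays non-negative for every $\lambda$, so

$$\sigma(J[h])^2\le4Ts\,\sigma(\hat n[h^2]).$$

With (10) and (12) this gives the required bound for the expectation of $J[h]$ in a cold vector. Polarization extends it to matrix elements between cold vectors, and we take one of them to be $J[h]\Psi$. ∎

## IV. Propagation of a fast particle

We add a boson of momentum $k$ and velocity $v=2k=L^\vartheta$, where

$$2/5<\vartheta<a/2 .$$

This choice is possible precisely because $a>4/5$. High-velocity expansions are familiar from inverse scattering [16]. The difficulty here is that the target is a thermal gas much longer than $v^2$.

For a vector-valued function $\Psi(x)$ define $\Gamma\Psi=\int\psi^\dagger(x)\Psi(x)\,dx$. The commutation relations give exactly

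$$(\mathcal L-k^2)\Gamma=\Gamma\mathsf H,\qquad\mathsf H=-\partial_x^2+V(x)+\mathcal L-k^2.\tag{14}$$

**Lemma 3.** *Let $\Phi$ be cold, $\|\Phi\|\le1$, and fix $M$. There is a smooth function $\xi(x)$ on $|x|\le L/3$, with $\xi$ and all its derivatives cold and of norm $\prec1$, such that $\|\mathsf H\,e^{ikx}\xi\|\le L^{-M}$ and*

$$\Big\|\xi(x)-\Phi+\frac iv\,[x\mathcal L+\mathcal V(x)]\Phi\Big\|\prec\frac{1+x^2}{v^2},\qquad\mathcal V(x)=\int_0^xV(y)\,dy.\tag{15}$$

If $\xi'=iK\xi$, then $e^{-ikx}\mathsf He^{ikx}\xi=(vK+K^2-iK'+\mathcal L+V)\xi$. Iterate $K=-(\mathcal L+V+K^2-iK')/v$ a finite number of times. The bracket becomes smaller than any prescribed power of $1/v$, with

$$K=-(\mathcal L+V)/v-iV'/v^2+v^{-3}K_3,\qquad K_3\prec1,$$

where $K_3$ is a polynomial in $\mathcal L$, $1/v$, $V$ and the derivatives of $V$. It suffices to solve $\xi'=iK\xi$, $\xi(0)=\Phi$, with an error that is small together with its derivative.

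We first remove the forward-scattering phase. Let $w_0=w-g/L$, and let $w_1$ be its periodic primitive with $w_1(0)=0$. Put

$$G(x)=\exp\Big\{-\frac iv\Big[\int_0^xU+\sum_iw_1(x-x_i)\Big]\Big\},\qquad J_x=J[w_0(x-\cdot)].$$

Then $G^\dagger\mathcal LG=\mathcal L+J_x/v+v^{-2}\sum_iw_0(x-x_i)^2\prec1$, so $G$ preserves cold vectors, and likewise $G^\dagger$. Set $\mathcal L_1=\mathcal L+gN/L$ and $\xi=Ge^{-i\mathcal L_1x/v}\eta$. The equation becomes

$$\eta'=\mathsf B\eta,\qquad\mathsf B=e^{i\mathcal L_1x/v}\big[v^{-2}(V'-iJ_x)+O(v^{-3})\big]e^{-i\mathcal L_1x/v},\tag{16}$$

where $O(v^{-3})$ denotes an operator $\prec v^{-3}$.

A direct bound on $\int\mathsf B\,dx$ gives $L/v^2$, which is large. The gain comes from the current. For $|x-x_0|\le v$, Lemma 2(iii) with $h(y)=\int_{x_0}^xw_0(z-y)\,dz$ gives

$$\Sigma(x)\equiv\int_{x_0}^x(V'-iJ_z)\,dz\prec v^{1/2}.$$

Divide the path into $O(L/v)$ blocks of length at most $v$, and integrate by parts in each block. The derivative either acts on $\eta$ or produces $(i/v)[\mathcal L_1,\Sigma]\prec v^{-1/2}$. With the norm $|||\eta|||=\sup\|\eta\|+v\sup\|\eta'\|$, each block contributes $\prec v^{-2}v^{1/2}|||\eta|||$. Hence the iterates $\eta_0=G(0)^\dagger\Phi$ and $\eta_{j+1}=\int_0^x\mathsf B\eta_j$ are cold and satisfy

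$$|||\eta_{j+1}|||\prec\big(Lv^{-5/2}+v^{-1}\big)\,|||\eta_j|||$$

up to negligible errors. The prefactor is a negative power of $L$. The sum $\eta_0+\dots+\eta_j$ solves (16) with the error $-\mathsf B\eta_j$. For large $j$ this error and its derivative are below any prescribed power of $L$. Differentiating the recursion bounds the higher derivatives. Finally, two iterations of $\xi=\Phi+i\int_0^xK\xi$ give (15). ∎

We now use the conservation of $\tau$. Take two solutions $\Psi_j=e^{ikx}\xi_j$ with data $\Phi_j$. Let $\chi$ be a smooth cutoff equal to one for $|x|\le L/4$ and zero for $|x|\ge L/4+1$. Then

$$\mathsf H\chi\Psi_j=F_j+O(L^{-M}),\qquad F_j=-2\chi'\Psi_j'-\chi''\Psi_j .$$

The sources $F_j$ create and remove the fast particle far from the origin. Since $\tau$ commutes with $\mathcal L$, Eq. (14) implies

$$\langle\Gamma\chi\Psi_1,\tau\Gamma F_2\rangle=\langle\tau\Gamma F_1,\Gamma\chi\Psi_2\rangle+O(L^{C-M}),$$

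with $C$ independent of $M$. Two observations remove $\Gamma$ from this identity.

First, $\tau\Gamma F-\Gamma\tau F$ is negligible. At $r=L/5$ we have $\tau_r\Gamma F=\Gamma\tau_rF$. The vector $\Gamma(\tau-\tau_r)F$ is negligible by (13), because $\Gamma$ is bounded by $\sqrt{N+1}$. Furthermore, $\|(\mathcal L-k^2)^m\Gamma F\|=\|\Gamma\mathsf H^mF\|\prec L^Ck^m$ for all $m$. Thus the moderate vector $\Gamma F$ has frequencies in $[0,2k^2]$ up to a negligible error. Equations (5) and (6) then give

$$\|(\tau-\tau_r)\Gamma F\|\le L^Ce^{\beta v^2-L^a}+\text{negligible},$$

which is negligible since $2\vartheta<a$.

Second, the fast particle is effectively distinguishable. We have

$$\langle\Gamma\Xi_1,\Gamma\Xi_2\rangle=\int\langle\Xi_1,\Xi_2\rangle\,dx+\iint\langle\psi(y)\Xi_1(x),\psi(x)\Xi_2(y)\rangle\,dx\,dy .$$

In our case each $\Xi_j$ is $e^{ikx}$ times a compactly supported cold envelope. Each integration by parts in $y$ gains a factor $1/k$. The derivatives of the envelope and of $\psi(y)$ cost only factors $\prec1$, since $\sum_ip_i^{2m}\prec L$ for every $m$. The exchange term is therefore negligible.

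What remains is the matrix element of $[\mathsf H,\tau]=[V,\tau]$ between $\chi\Psi_1$ and $\chi\Psi_2$. By Lemma 2(ii) only $|x|\le r=L^\delta$ contributes, so

$$\int_{-r}^r\langle\xi_1,[V(x),\tau]\xi_2\rangle\,dx=O(L^{C-M}).\tag{17}$$

We take $M$ large and insert (15). Up to an error $\prec r^3/v^2$, the left side is the matrix element between $\Phi_1$ and $\Phi_2$ of

$$\Big[\int_{-r}^rV,\tau\Big]+\frac iv\int_{-r}^r[\mathcal V,[\mathcal V',\tau]]\,dx+\frac iv\Big[\Big[H,\int_{-r}^rxV\Big],\tau\Big].$$

The operator $\int_{-r}^rV$ is a constant plus $gN$ plus an operator supported in $|y|\ge r-1$. The first term is therefore negligible. So is the second, because its integral equals $\frac12[\mathcal V(r)+\mathcal V(-r),[\int_{-r}^rV,\tau]]$.

In the third term, $\int_{-r}^rx\,w(x-y)\,dx=gy$ for $|y|\le r-1$. Hence $i[H,\int xV]$ is $2gP$ plus an operator supported in $|y|\ge r-1$. Equation (17) becomes

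$$\frac{2g}{v}\langle\Phi_1,[P,\tau]\Phi_2\rangle\prec\frac{r^3}{v^2}.$$

Here $g>0$, $\delta$ is arbitrary, and $\Phi_1$ may be chosen along the cold vector $[P,\tau]\Phi_2$. We conclude that

$$[P,\tau]\prec v^{-1}.\tag{18}$$

## V. From total momentum to local observables

Consider sums $Q$ of $O(L)$ local polynomials as in Lemma 2(i), with boundedly many per unit length. Those with $[Q,\tau]\prec v^{-1}$ form a Lie algebra. To see this, keep in $Q_1$ and $Q_2$ only the terms within $L^\delta$ of the origin. By Lemma 2(ii), this changes $[Q_j,\tau]$ and $[[Q_1,Q_2],\tau]$ negligibly. The truncated operators are $\prec L^\delta$, so the Jacobi identity gives $[[Q_1,Q_2],\tau]\prec L^\delta v^{-1}$ for every $\delta$.

This Lie algebra contains $H$ and $P$. Let $\mathcal S$ be the space of polynomials $f$ in the derivatives of $U$ for which it contains $\hat n[f]$. The relations

$$[H,P]=i\hat n[U'],\qquad i[P,\hat n[f]]=\hat n[f'],\qquad[\hat n[f],[H,\hat n[h]]]=2\hat n[f'h']$$

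show that $U'\in\mathcal S$, and that $f,h\in\mathcal S$ imply $f'\in\mathcal S$ and $f'h'\in\mathcal S$.

Call $q$ a multiplier if $qf'h'\in\mathcal S$ for all $f,h\in\mathcal S$. The constant 1 is a multiplier. If $q$ is a multiplier and $u\in\mathcal S$, so is $qu''$, because

$$2u''f'h'=f'(u'h')'+h'(u'f')'-u'(f'h')'.$$

Thus $\mathcal S$ contains $q\,[(U'')^2+(U''')^2]$ for every polynomial $q$ in $\mathbf U=(U''',U^{(4)},U^{(5)})$.

To pass to arbitrary functions we use the norm $\|Y\|_\#=\|\rho^{1/4}Y\rho^{1/4}\|_2$, where $\|\cdot\|_p$ is the Schatten norm. It is at most $\|Y\Omega\|$ when $Y^\dagger=\pm Y$. Let $f$ be supported in a unit interval near $x$, outside $[-r,r]$. Then $[\hat n[f],\tau]=[\hat n[f],\tau-\tau_r]$. Hölder's inequality and $\|X\rho^{1/4}\|_4^4\le\rho(X^4)$, valid for self-adjoint $X$, bound its norm by $C\sup|f|\,\ell(x)\,\epsilon_L(r)^{1/2}$. Near the origin we omit $\tau_r$. Summing over intervals,

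$$\|[\hat n[f],\tau]\|_\#\le C\sup_x|f(x)|\,e^{-|x|^b/4}.\tag{19}$$

The functions for which the left side tends to zero as $L\to\infty$ thus form a space closed in this weighted norm. The modification of $U$ near $\pm L/2$ does not matter, by (19). By (2), the Taylor series of $e^{i\boldsymbol\lambda\cdot\mathbf U}$ is dominated by a power of $e+|x|$. We may therefore take $q$ to be any trigonometric polynomial in $\mathbf U$. By (3) and the Stone-Weierstrass theorem, these approximate any bounded continuous function, boundedly and locally uniformly. Since $(U'')^2+(U''')^2>0$, we obtain $\|[\hat n[f],\tau]\|_\#\to0$ for every $f\in C_c^\infty$.

For $Y=[\hat n[f],\tau]$, Lemma 1 gives $\|\mathcal L^mY\Omega\|\le2\|(\mathrm{ad}_H^m\hat n[f])\Omega\|\le C_m$. The part of $Y\Omega$ with $|\mathcal L|\le s$ has norm at most $e^{\beta s/4}\|Y\|_\#$. So both $Y\Omega$ and $\mathcal LY\Omega$ tend to zero, which means that

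$$\|[Q,\tau]\Omega\|\to0\qquad\text{for }Q=\hat n[f]\text{ and }Q=J[f'].\tag{20}$$

Let $\mathcal Z$ be the set of fixed bounded local operators $O$ with $\|[O,\tau]\Omega\|\to0$. We show that it contains every bounded local operator, and then that $\tau$ is constant.

*Limits and products.* By Lemma 1, the reduced thermal states on a fixed interval have bounded mean particle number and kinetic energy. They form a relatively compact set in trace norm. Bounded strong convergence $O_j\to O$ on this interval therefore implies $\sup_L\|(O_j-O)\Omega\|\to0$. As $\|[O,\tau]\Omega\|\le2\|O\Omega\|$, the set $\mathcal Z$ is closed under such limits.

The displacement operators $D(f)=\exp\int(f\psi^\dagger-\bar f\psi)$, $f\in C_c^\infty$, do bounded work. If $Y$ is uniformly bounded and $Y\Omega\to0$, Eq. (7) thus gives $YD(f)\Omega\to0$. Their linear combinations approximate every local $O$ boundedly and strongly, by Kaplansky's density theorem. Hence $YO\Omega\to0$, and $\mathcal Z$ is closed under products.

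*Number-conserving operators.* Let $Q$ be as in (20), with $f$ real, and let $W=e^{itQ}$, $0\le t\le1$. This is a local phase or a local change of coordinates, so $W^\dagger HW-H$ is a local polynomial. Lemma 1 gives $\|\mathcal L^mW\Omega\|\le C_m$. Split $W=\sum_jW_j$ smoothly into pieces with frequencies of order $2^j$. Then $\|W_j\Omega\|\le C_m2^{-jm}$.

By (6) and (20), $[Q,\tau]W_j\Omega\to0$ for each $j$. Lemma 1, applied with $s\le C2^j$ to multiples of $W_j\Omega$ and $\tau W_j\Omega$, gives $\|[Q,\tau]W_j\Omega\|\le C2^{-j}$ uniformly in $L$. Hence $[Q,\tau]W\Omega\to0$, and Duhamel's formula shows that $e^{iQ}\in\mathcal Z$.

These unitaries generate all number-conserving operators on an interval, as is known for the current algebra [17]. Indeed, an operator that commutes with all the phases is a function of the positions. Invariance under the changes of coordinates makes it constant at each fixed particle number.

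*All local operators.* Take a normalized $f\in C_c^\infty$ and a disjoint translate $f_r$, supported in $x>r$ at a distance of order $r$. Let $X\in\mathcal Z$ be the second quantization of the reflection $1-|f-f_r\rangle\langle f-f_r|$, which exchanges the two modes. Then $D(\lambda f)=XD(\lambda f_r)X$, and $D(\lambda f_r)$ commutes with $\tau_r$. Therefore

$$\limsup_L\|[D(\lambda f),\tau]\Omega\|\le\limsup_L\big(\|(\tau-\tau_r)X\Omega\|+\|(\tau-\tau_r)D(\lambda f_r)X\Omega\|\big).$$

The unitaries $X$ and $D(\lambda f_r)X$ change $H$ only near the two modes. They change its one-body part by at most $C\ell(r)$ per particle and its two-body part by at most $C$ per pair. By (10), each does work at most $C\ell(r)^2$. Equations (5) and (7) bound the right side by $C\ell(r)r^{-b/2}$. Letting $r\to\infty$ gives $D(\lambda f)\in\mathcal Z$, and hence every local operator belongs to $\mathcal Z$.

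*The variance.* The last step adapts the relative-entropy argument for uniqueness of 1D equilibrium states [18]. Take two copies of the gas in the state $\Omega_2=\Omega\otimes\Omega$. Let $\mathcal R$ rotate their fields into each other by a smooth angle $\alpha(x)$, equal to $\pi/2$ for $|x|\le r$ and zero for $|x|\ge r+1$. A complete exchange leaves the energy density invariant, so work is done only near $\pm r$. By (10) it is at most $C\ell(r)^2$.

The operator $\mathcal R$ is a bounded strong limit of sums of products of local operators of the two copies. Hence $[\mathcal R,\tau\otimes1]\Omega_2\to0$. Also $\mathcal R(1\otimes\tau_r)=(\tau_r\otimes1)\mathcal R$. It follows that

$$\|(\tau\otimes1-1\otimes\tau)\Omega_2\|\le\|[\mathcal R,\tau\otimes1]\Omega_2\|+\|((\tau-\tau_r)\otimes1)\mathcal R\Omega_2\|+\epsilon_L(r).$$

The square of the left side is $2[\rho(\tau^2)-\rho(\tau)^2]$. By (7), the second term on the right is at most $C\ell(r)r^{-b/2}$. Taking $L\to\infty$ and then $r\to\infty$ completes the proof of the theorem. ∎

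## VI. Phase diagram

Reference [1] uses the variables $t=T/ng$ and $\kappa=E_*/ng$, where $n$ is the density and $E_*$ the energy scale of the disorder. With $\gamma\ll1$ the dimensionless coupling, it places the insulator at $\kappa>\kappa_c(t)$. The estimates are $\kappa_c\sim1$, $t^{2/3}\gamma^{1/3}$ and $t^{1/3}$ in three successive ranges of temperature. Our theorem holds at every point of this plane with $t>0$. On neither side of the line is there a non-trivial exponentially localized integral of motion. The line may still mark a sharp slowing down of the dynamics.

The interaction is essential. For free bosons, with the chemical potential below the spectrum, consider the projector onto the empty state of an exponentially localized orbital. It satisfies (5) and has a non-zero variance. An arbitrarily weak smooth repulsion leaves no operator with both properties.

The theorem also restricts local memory. Let $O$ be a bounded, self-adjoint, number-conserving local observable, and let $\bar O$ be its infinite-time average. This is the usual candidate for a local integral of motion [19], and its variance is the long-time average of the connected autocorrelation function of $O$. Therefore either this memory vanishes in the thermodynamic limit, or $\bar O$ is not exponentially localized.

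Finally, the result gives a lower bound on tails. Suppose an integral of motion has a variance bounded away from zero and obeys the first condition in (5). Then for every $a>4/5$ and all large $L$,

$$\epsilon_L(L/5)>e^{-L^a}.$$

This is much larger than the many-body level spacing, which is exponentially small in $L$. The avalanche argument [20] predicts that such tails are unstable against thermal inclusions. That last inference is heuristic and is not part of our proof.

## VII. Concluding remarks

The theorem does not establish a positive dc conductivity, and it does not exclude conserved quantities with slower tails. The exponent $4/5$ comes from the block estimate in Lemma 3, and we do not claim that it is optimal.

The range of the interaction and the correlation length of the disorder may be arbitrarily small, but they must be non-zero. The strict contact and white-noise limits remain open, and the estimate of Ref. [9] suggests that white noise is a marginal case. The proof also needs particles with energies growing as a power of $L$. It does not apply to lattice bands or to traps from which hot atoms escape [11], and it is compatible with very long-lived localization in present experiments.

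## References

1. Aleiner, I.L., Altshuler, B.L. & Shlyapnikov, G.V. *Nature Phys.* **6**, 900 (2010); arXiv:0910.4534.
2. Basko, D.M., Aleiner, I.L. & Altshuler, B.L. *Ann. Phys.* **321**, 1126 (2006).
3. Michal, V.P., Aleiner, I.L., Altshuler, B.L. & Shlyapnikov, G.V. *Proc. Natl Acad. Sci. USA* **113**, E4455 (2016).
4. Serbyn, M., Papić, Z. & Abanin, D.A. *Phys. Rev. Lett.* **111**, 127201 (2013); Huse, D.A., Nandkishore, R. & Oganesyan, V. *Phys. Rev. B* **90**, 174202 (2014).
5. Ros, V., Müller, M. & Scardicchio, A. *Nucl. Phys. B* **891**, 420 (2015).
6. Imbrie, J.Z. *J. Stat. Phys.* **163**, 998 (2016).
7. Borgnia, D.S. et al. Many-body localization in one-dimensional spin chains. arXiv:2612.43760.
8. De Roeck, W., Huveneers, F., Müller, M. & Schiulaz, M. *Phys. Rev. B* **93**, 014203 (2016).
9. Gornyi, I.V., Mirlin, A.D., Müller, M. & Polyakov, D.G. *Ann. Phys. (Berlin)* **529**, 1600365 (2017).
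10. Nandkishore, R. *Phys. Rev. B* **90**, 184204 (2014).
11. Bertoli, G., Altshuler, B.L. & Shlyapnikov, G.V. Many-body localization in continuum systems: two-dimensional bosons. arXiv:1903.07352.
12. Grison, V. & Dupuis, N. From Bose glass to many-body localization in a one-dimensional disordered Bose gas. arXiv:2512.13832.
13. Azaïs, J.-M. & Wschebor, M. *Level Sets and Extrema of Random Processes and Fields* (Wiley, 2009).
14. Lewin, M. *J. Funct. Anal.* **260**, 3535 (2011).
15. Hansen, F. & Pedersen, G.K. *Bull. London Math. Soc.* **35**, 553 (2003).
16. Enss, V. & Weder, R. *J. Math. Phys.* **36**, 3902 (1995).
17. Goldin, G.A. *J. Math. Phys.* **12**, 462 (1971).
18. Araki, H. *Commun. Math. Phys.* **44**, 1 (1975); Fröhlich, J. & Pfister, C. *Commun. Math. Phys.* **81**, 277 (1981).
19. Chandran, A., Kim, I.H., Vidal, G. & Abanin, D.A. *Phys. Rev. B* **91**, 085425 (2015).
20. De Roeck, W. & Huveneers, F. *Phys. Rev. B* **95**, 155129 (2017).
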